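\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\epsilon}
\newcommand{\inner}[1]{\langle #1\rangle}

\title{On the minimal entropy of higher rank manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
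We prove the local form of the minimal entropy conjecture in higher rank. A closed locally
symmetric space without rank one factors strictly minimizes the normalized volume entropy in
a $C^0$ neighborhood of its metric, and even among the Gromov--Hausdorff close manifolds that
map to it with degree one. For irreducible symmetric spaces we show that the entropy is not
twice differentiable at this minimum: it grows at least like $|t|^{4/3}$ along every nontrivial
linear deformation. The proofs combine the barycenter method with a tensor tomography theorem
for the geodesics of a single regular direction.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the following spaces.

\begin{Definition}\label{def:hr}
A closed Riemannian $n$-manifold $(M,g_0)$ is a {\em higher rank manifold} if:
\begin{enumerate}
\item its universal cover $X$ is a symmetric space of noncompact type;
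\item no finite cover of $M$ has a rank one manifold as a Riemannian factor;
\item the ratio $h_j^2/n_j$ is the same for all irreducible factors of $X$, where $n_j$ is
the dimension of the factor and $h_j$ is its volume entropy.
\end{enumerate}
\end{Definition}

\begin{Remark}
Every compact quotient of an irreducible symmetric space of rank at least two is included,
starting with $\mathrm{SL}_3(\R)/\mathrm{SO}(3)$. So are the irreducible compact quotients of
products. Condition (3) only fixes the relative scale of the factors. It selects the locally
symmetric metric of least normalized entropy, see \cite{CF1}.
\end{Remark}

The {\em volume entropy} $h(g)$ of a closed Riemannian $n$-manifold $(N,g)$ is the exponential
growth rate of the volumes of balls in its universal cover. The {\em normalized entropy} is the
scale invariant quantity
$$\Ent(g)=h(g)\Vol(N,g)^{1/n}.$$
The {\em minimal entropy conjecture} goes back to Katok \cite{Ka} and Gromov \cite{Gr}. It
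predicts that the locally symmetric metric minimizes $\Ent$.

Besson, Courtois and Gallot proved it within the conformal class \cite{BCG91}, and then in full
for rank one spaces \cite{BCG95}. Connell and Farb \cite{CF1} treated products of rank one
spaces of dimension at least three, and Merlin \cite{Me} treated products of hyperbolic planes.
The entropy and minimal volume bounds of Connell and Su\'arez-Serrato for higher graph manifolds
\cite{CS} come from the rank one argument. That argument rests on a sharp pointwise bound for
the Jacobian of the barycenter map, which uses that the Hessian of a Busemann function is a
quadratic expression in its gradient. In higher rank this is false in general, and the Jacobian
bound of \cite{CF2} is not sharp. For irreducible $X$ of rank at least two, we have not found
in the literature a proof that $g_0$ is even a local minimum.

We prove this for every higher rank manifold, in a neighborhood that involves no curvature
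bounds and allows the topology to change.

\begin{Definition}
Let $f:N\to M$ be a map of degree one between closed connected oriented $n$-manifolds, and let
$g$ be a metric on $N$. Let $\wh N$ be the cover of $N$ associated with $\ker f_*$, and let
$\wh f:\wh N\to X$ be a lift of $f$. We call $f$ an {\em $\eps$-approximation} if, for all
$x,x'\in\wh N$,
$$(1+\eps)^{-1}d_0(\wh fx,\wh fx')-\eps\le d_g(x,x')\le(1+\eps)\,d_0(\wh fx,\wh fx')+\eps .$$
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{thm:main}
For every oriented higher rank manifold $(M,g_0)$ there is an $\eps>0$ with the following
property. If $f:(N,g)\to(M,g_0)$ is an $\eps$-approximation, then
$$\Ent(g)\ge\Ent(g_0).$$
Equality holds if and only if $f$ is homotopic to a homothety.
\end{Theorem}

\begin{Corollary}\label{cor:c0}
For every higher rank manifold $(M,g_0)$ there is an $\eps>0$ such that each metric $g$ with
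$(1+\eps)^{-1}g_0\le g\le(1+\eps)g_0$ satisfies $\Ent(g)\ge\Ent(g_0)$, with equality only if
$g$ is homothetic to $g_0$.
\end{Corollary}

By Manning's inequality \cite{Ma}, both statements also hold for the topological entropy of the
geodesic flow. The strictness fails without condition (2) of Definition \ref{def:hr}, as
products of hyperbolic surfaces show.

Write $\ell_g(\gamma)$ for the least $g$-length of a loop freely homotopic to $\gamma$. The next
corollary is a higher rank counterpart, in the $C^0$ topology, of a theorem of Guillarmou and
Lefeuvre \cite{GL} on Anosov metrics.

\begin{Corollary}\label{cor:mls}
Let $g$ be as in Corollary \ref{cor:c0}. If $\ell_g(\gamma)\ge\ell_{g_0}(\gamma)$ for all
$\gamma\in\pi_1(M)$, then $\Vol(M,g)\ge\Vol(M,g_0)$, with equality only if $g$ is isometric to
$g_0$.
\end{Corollary}

In negative curvature the entropy depends smoothly on the metric \cite{KKPW}, so local questions
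can be approached through the second variation. Our second theorem shows that in higher rank
there is no finite second variation.

\begin{Theorem}\label{thm:cusp}
Suppose that $X$ is irreducible of rank at least two. Let $k$ be a smooth symmetric $2$-tensor on
$M$ that is not of the form $a\,g_0+\mc L_Vg_0$, with $a\in\R$ and $V$ a vector field. Then there
is a $c>0$ such that, for all small $t$,
$$\Ent(g_0+tk)\ge\Ent(g_0)+c\,|t|^{4/3}.$$
\end{Theorem}

Both theorems depend on a linear statement. Let $\rho$ be half the sum of the positive restricted
roots, counted with multiplicity. Let $\Omega\subset SM$ be the bundle of unit vectors that point
in the direction of $\rho$ in some Weyl chamber. It is invariant under the geodesic flow, and in
higher rank it has positive codimension. A function in $L^2(\Omega)$ has {\em degree at most $m$}
if on almost every fiber it is the restriction of a polynomial of degree at most $m$.

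\begin{Theorem}\label{thm:tomo}
Let $M$ be a closed locally symmetric space of noncompact type. Suppose that the derivative of
$v\in L^2(\Omega)$ along the geodesic flow is an $L^2$ function of degree at most $m$, with
$m\ge1$. Then $v$ has degree at most $m-1$.
\end{Theorem}

In rank one, where $\Omega=SM$, this is the tensor tomography theorem of Guillemin--Kazhdan
\cite{GK} and Croke--Sharafutdinov \cite{CSh}.

\begin{Remark}
We use the barycenter map of \cite{BCG95}. Its Jacobian may exceed one, by an amount quadratic in
certain moments of the boundary measures. We show that the integral of this excess is negligible
compared with the loss in the Cauchy--Schwarz inequality. Otherwise, rescaling the moments would
produce a nonzero solution of a linearized eikonal equation. The extra flat directions turn such
a solution into an $L^2$ coboundary, and Theorem \ref{thm:tomo} then forces it to vanish.

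The use of the flat directions is a version of the higher rank trick of Katok and Spatzier
\cite{KS}. The raising and lowering operators in the appendix are those of \cite{GK}. Theorem
\ref{thm:cusp} uses Katok's method \cite{Ka} of bounding entropy by average length, and its
exponent comes from the balance between elastic and random energy familiar from \cite{IM}.
\end{Remark}

\begin{Remark}
We do not prove the global conjecture. The constant $\eps$ comes from a compactness argument, so
it depends on $M$ and is not explicit. We expect the exponent $4/3$ to be sharp, but we prove only
the lower bound.
\end{Remark}

Section \ref{sec:proofs} contains the proofs, except for those of Theorem \ref{thm:tomo} and
Proposition \ref{prop:linear}. These use only representation theory and are given in the appendix.

\section{Proofs}\label{sec:proofs}

Let $G$ be the identity component of the isometry group of $X$. We pass to a finite regular cover
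of $M$, and to the corresponding cover of $N$, so that $M=\Gamma\backslash X$ with
$\Gamma\subset G$. This does not affect the inequalities. It does not affect the equality cases
either. Indeed, $X$ has no nontrivial isometry of bounded displacement, so a homothety
$\wh N\to X$ at bounded distance from $\wh f$ is equivariant for the original group. In Theorem
\ref{thm:cusp} one averages $V$ over the deck group.

Let $K$ be the stabilizer of $o\in X$, and write $\mf g=\mf k\oplus\mf p$ with $\mf p=T_oX$. Fix a
maximal abelian subspace $\mf a\subset\mf p$ and a positive chamber, and let $K_0$ be the
centralizer of $\mf a$ in $K$. Regard $\rho$ as a vector of $\mf a$, and set
$$\xi_0=\rho/|\rho|,\qquad a_t=\exp(t\xi_0),\qquad h_0=h(g_0)=2|\rho|.$$
The vector $\xi_0$ is regular.

Let $\partial X$ be the Furstenberg boundary, that is, the set of Weyl chambers at infinity. For
$\theta\in\partial X$, let $B_\theta$ be the Busemann function of the direction $\rho$ in $\theta$,
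normalized to vanish at $o$. It is smooth and convex, and $\Delta B_\theta=h_0$. Put
$$\xi(y,\theta)=\nabla B_\theta(y),\qquad P(y,\theta)=e^{-h_0B_\theta(y)}.$$
Then $P$ is the Poisson kernel: the probability measure on $\partial X$ invariant under the
stabilizer of $y$ is $\nu_y=P(y,\cdot)\nu_o$. We have
\begin{equation}\label{eq:iso}
\int\xi\,d\nu_y=0,\qquad \int\xi\otimes\xi\,d\nu_y=\frac1nI,\qquad
\int\nabla^2B_\theta\,d\nu_y=\frac{h_0}nI .
\end{equation}
The first two identities follow from $K$-invariance and condition (3). The third then follows by
differentiating $\int P\,d\nu_o=1$ twice.

The field $\xi$ identifies $\Omega$ with $\Gamma\backslash(X\times\partial X)=\Gamma\backslash G/K_0$,
in such a way that $\xi=g_*\xi_0$ at the point represented by $g\in G$. The Haar measure on
$\Omega$ is $d\nu_y\,dy$, and the geodesic flow is right translation by $a_t$. The leaves
$\theta=\mathrm{const}$ are right orbits of an Iwasawa subgroup, whose Lie algebra we call
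$\mf s=\mf a\oplus\mf n$.

A {\em tensor field on $\Omega$} is a $\Gamma$-invariant field $T(y,\theta)$ of tensors at $y$, and
$\nabla$ differentiates in $y$ with $\theta$ fixed. Define
$$T'=P^{-1}\nabla(PT)=\nabla T-h_0\,\xi\otimes T,\qquad \mc DZ=\tr Z'=P^{-1}\dv(PZ),$$
where $Z$ is a vector field. Let $Y_j$ be an orthonormal basis of $\mf p$, and let
$\widetilde Y_j\in\mf s$ project to $Y_j$. If $Z=\sum z_j\,g_*Y_j$, then
\begin{equation}\label{eq:D}
\mc DZ=\sum_j\widetilde Y_jz_j ,
\end{equation}
because both sides define the negative of the adjoint of $\nabla$. We call $Z$ {\em $K$-finite} if
the functions $z_j$ are $K$-finite. Let $\mc T$ be the space of smooth $K$-finite functions on
$\Omega$.

\begin{Lemma}\label{lem:poisson}
\begin{enumerate}
\item[(a)] The components of the tensors $\nabla^jP(o,\cdot)$, $j\ge0$, span the $K$-finite
functions on $\partial X$.
\item[(b)] Every $\psi\in\mc T$ can be written as $\psi_0+\mc DZ$, where $\psi_0\in C^\infty(M)$
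and $Z$ is smooth and $K$-finite.
\item[(c)] If $T$ is a $G$-invariant tensor field on $X\times\partial X$, then $\tr T''=\mc CT$,
where the trace is over the two new indices and $\mc C$ is a parallel endomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The span is $K$-invariant and consists of $K$-finite functions. If it were proper, some
$K$-finite $\tau\ne0$ would be orthogonal to it. The analytic function $y\mapsto\int\tau\,d\nu_y$
would then vanish identically. But $\nu_y$ tends to the point mass at $\theta$ as $y$ runs along a
regular ray towards $\theta$. Hence $\tau=0$, a contradiction.

(b) Put $T_j=P^{-1}\nabla^jP$. By (a) and the existence of $K$-equivariant right inverses, $\psi$
is a finite sum $\sum S_j\cdot T_j$, where the $S_j$ are smooth tensor fields on $M$. For $j\ge1$,
contracting $S_j$ with $T_{j-1}$ gives a $K$-finite vector field $Z$ with
$\mc DZ=S_j\cdot T_j+(\dv S_j)\cdot T_{j-1}$. The claim follows by induction on $j$.

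(c) Fix $\theta$. The section $PT$ corresponds to the function
$g\mapsto P(go,\theta)\,T(o,g^{-1}\theta)$ on $G$. This is a matrix coefficient of the principal
series representation on densities on $\partial X$, so it is an eigenfunction of the Casimir
operator of $G$. That operator differs from $\tr\nabla^2$ by the Casimir operator of $K$, which
acts as a parallel endomorphism.
\end{proof}

The next proposition is the only place where higher rank enters the proof of Theorem
\ref{thm:main}. It is proved in Appendix \ref{app}.

\begin{Proposition}\label{prop:linear}
Let $M$ be a higher rank manifold. Let $\mc E$ be an $L^2$ vector field on $\Omega$, and let $u$
be a linear functional on $\mc T$. Assume that:
\begin{enumerate}
\item[(i)] $u(\mc DZ)=\int_\Omega\mc E\cdot Z$ for every smooth $K$-finite vector field $Z$;
\item[(ii)] the function $\mc E\cdot\xi$ has degree at most two;
\item[(iii)] $u$ vanishes on the functions of degree at most one.
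\end{enumerate}
Then $u=0$.
\end{Proposition}

We now construct the barycenter map. Let $f:(N,g)\to M$ be an $\eps$-approximation, and let
$\wh h(g)\le h(g)$ be the volume growth rate of $\wh N$. Assume that $\wh h(g)<h_0$. For
$x\in\wh N$, the measure
$$e^{-h_0d(x,z)}\,d\nu_{\wh f(z)}(\theta)\,dz$$
on $\wh N\times\partial X$ is then finite. Let $\lambda_x$ be its normalization to a probability
measure. Let $\widetilde\mu_x$ and $\mu_x$ be the projections to $\partial X$ of the measure and of
$\lambda_x$, respectively. These families are $\Gamma$-equivariant, and
$\widetilde\mu_x\le e^{h_0d(x,x')}\widetilde\mu_{x'}$.

\begin{Lemma}\label{lem:close}
Let $f_i:(N_i,g_i)\to M$ be $\eps_i$-approximations with $\eps_i\to0$ and $\wh h(g_i)<h_0$. If
$x_i\in\wh N_i$ and $\wh f_i(x_i)\to y$, then $\mu_{x_i}\to\nu_y$ weakly.
\end{Lemma}

\begin{proof}
The maps $\wh f_i$ are onto. For $y\in X$ choose $x_i(y)\in\wh f_i^{-1}(y)$, and put
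$\alpha^i_y=\widetilde\mu_{x_i(y)}/\|\widetilde\mu_{x_i(o)}\|$. Then
$$\alpha^i_y\le e^{h_0((1+\eps_i)d_0(y,y')+\eps_i)}\alpha^i_{y'},$$
and a different choice of $x_i(y)$ changes the numerator by a factor of at most $e^{h_0\eps_i}$.
So a subsequence converges weakly, locally uniformly in $y$, to an equivariant family $\alpha_y$
with $\alpha_y\le e^{h_0d_0(y,y')}\alpha_{y'}$ and $\|\alpha_o\|=1$. It suffices to show that
$\alpha_y=\nu_y$.

We can write $\alpha_y=e^{-h_0b_\theta(y)}\alpha_o$, where each $b_\theta$ is $1$-Lipschitz and
vanishes at $o$. The Lipschitz vector field $\int\xi\,d\alpha_y$ descends to $M$. Its divergence is
$$h_0\int(1-\nabla b_\theta\cdot\xi)\,d\alpha_y .$$
The integrand is nonnegative, and the divergence has integral zero over $M$. So $b_\theta=B_\theta$
for $\alpha_o$-almost every $\theta$. Therefore $\|\alpha_y\|=\int P(y,\theta)\,d\alpha_o$ is a
harmonic function on $M$, and it equals $1$. By Lemma \ref{lem:poisson}(a), $\alpha_o=\nu_o$.
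\end{proof}

Consider the convex function $y\mapsto\int B_\theta(y)\,d\mu_x(\theta)$. By Lemma \ref{lem:close}
and the compactness of $M$, when $\eps$ is small its first two derivatives near $\wh f(x)$ are close
to those of the function defined by $\nu_{\wh f(x)}$. By \eqref{eq:iso} it has a unique critical
point $F(x)$, which is nondegenerate and close to $\wh f(x)$.

The cut locus has measure zero, so integrals against $\mu_x$ are $C^1$ in $x$ by dominated
convergence. The implicit function theorem then shows that $F$ is $C^1$. It descends to a map
$F:N\to M$ homotopic to $f$.

We write $\E$ for the integral against $\lambda_x$, with fields on $\Omega$ evaluated at
$(F(x),\theta)$. Thus $\E[\xi]=0$. For each continuous $\psi$ on $\Omega$, Lemma \ref{lem:close}
gives
\begin{equation}\label{eq:unif}
\sup_x\Big|\E[\psi]-\int\psi(F(x),\theta)\,d\nu_{F(x)}\Big|\longrightarrow0
\qquad\text{as }\eps\to0,
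\end{equation}
uniformly in $(N,g,f)$.

\begin{Proposition}\label{prop:volume}
There are $\eps_0,c>0$, depending only on $M$, with the following property. For every
$\eps_0$-approximation with $\wh h(g)<h_0$, we have $\|dF\|\le2n$ and
$$\Vol(N,g)-\Vol(M,g_0)\ge c\int_N(\|dF\|-1)_+^2 .$$
\end{Proposition}

\begin{proof}
All implied constants depend only on $M$ and on fixed test functions.

\smallskip
{\em Step 1: pointwise estimates.} Let $s=\nabla_xd(x,z)$, which is a unit vector, and let
$\bar s=\E[s]$. For a smooth tensor field $T$ on $\Omega$ and $v\in T_xN$,
\begin{equation}\label{eq:der0}
\nabla_v\E[T]=\E[\nabla_{dFv}T]-h_0\,\E\big[((s-\bar s)\cdot v)\,T\big].
\end{equation}
From now on let
$$T_*=\Big(n\,\xi\otimes\xi-I,\ \frac n{h_0}\nabla^2B-I\Big),\qquad W=(W_1,W_2)=\E[T_*].$$
Both components of $W$ are trace free. By \eqref{eq:iso} and \eqref{eq:unif}, $\sup|W|\to0$ as
$\eps\to0$. Applying \eqref{eq:der0} to $\E[\xi]=0$ gives
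$$(I+W_2)\,dF=A,\qquad\text{where }A=n\,\E[\xi\otimes s].$$
In particular $\|dF\|\le2n$ for small $\eps$.

Let $R:T_xN\to T_{F(x)}M$ be an orientation preserving isometry that maximizes $\tr(AR^{-1})$. Put
$$e=Rs-\xi,\qquad D=\E|e|^2=2-\frac2n\tr(AR^{-1}),\qquad \varrho^2=D+|W|^2 .$$
The maximum is nonnegative, so $0\le D\le2$. If $\det A\ge0$, the maximum is the sum of the singular
values of $A$, and hence $\det A\le(1-D/2)^n$. So $\det A\le1-D/2$ in all cases. Since $\tr W_2=0$,
the Jacobian $J=\det dF$ satisfies
\begin{equation}\label{eq:jac}
J\le1-\tfrac12D+C|W|^2 .
\end{equation}
We also have $AR^{-1}=I+W_1+n\,\E[\xi\otimes e]$, and therefore
\begin{equation}\label{eq:dF}
dF=(I+O(\varrho))R,\qquad J=1+O(\varrho).
\end{equation}

Let $\adj dF$ be the adjugate of $dF$, so that $dF\circ\adj dF=J\cdot I$. Define
$$\zeta=(\adj dF)^*(s-\bar s)-J\xi .$$
By \eqref{eq:dF}, $(\adj dF)^*=(I+\kappa)R$ with $|\kappa|=O(\varrho)$. Since $R\bar s=\E[e]$, we get
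$$\zeta=e+\big((1-J)I+\kappa\big)\xi-(I+\kappa)\E[e]+\kappa e .$$
Both $\xi$ and $\xi+e$ are unit vectors, so $e\cdot\xi=-|e|^2/2$. It follows that
\begin{equation}\label{eq:zeta}
\E|\zeta|^2=O(\varrho^2),\qquad \E\,\big|\zeta\cdot\xi-q_x(\xi)\big|=O(\varrho^2),
\end{equation}
where $q_x$ is a polynomial of degree at most two with coefficients of size $O(\varrho)$.

For $Y\in T_{F(x)}M$, formula \eqref{eq:der0} now reads
\begin{equation}\label{eq:der}
\nabla_{(\adj dF)Y}\E[T]=J\,\E[T'(Y)]-h_0\,\E[(\zeta\cdot Y)\,T].
\end{equation}
Finally, every $C^1$ vector field $V$ along $F$ satisfies
\begin{equation}\label{eq:stokes}
\int_N\tr\big(Y\mapsto\nabla_{(\adj dF)Y}V\big)=0 .
\end{equation}
For smooth $F$ and $V$ the integrand is $d\,F^*(\iota_V\mathrm{vol})$, and the general case follows by
$C^1$ approximation.

\smallskip
{\em Step 2: a sequence of counterexamples.} Put $\delta^2=\int_N\varrho^2$. By \eqref{eq:dF} it
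suffices to prove that $\Vol N-\Vol M\ge c\,\delta^2$ when $\eps$ is small. If this fails, there is
a sequence with $\eps_i\to0$ and $\Vol N_i-\Vol M<\delta_i^2/i$. We drop the index, and take limits
along a nonprincipal ultrafilter.

Integrating \eqref{eq:jac} gives $\frac12\int D\le\Vol N-\Vol M+C\int|W|^2$. Hence, for large $i$,
\begin{equation}\label{eq:contra}
0<\delta^2\le C\int_N|W|^2 .
\end{equation}
Since $\sup|W|\to0$ and $\Vol N\le\Vol M+\delta^2$, the volumes are bounded and $\delta\to0$. By
\eqref{eq:dF}, $\int_N|1-J|\to0$. We will contradict \eqref{eq:contra} by showing that
$\int|W|^2=o(\delta^2)$.

\smallskip
{\em Step 3: the rescaled moments tend to zero weakly.} Let $Z$ be a continuous vector field on
$\Omega$. By \eqref{eq:unif} and $\int|1-J|\to0$, we have $\int_N\E|Z|^2\to\|Z\|_{L^2}^2$. So by
\eqref{eq:zeta} the linear functional
$$Z\longmapsto\lim\ \frac{h_0}\delta\int_N\E[\zeta\cdot Z]$$
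is bounded on $L^2$. It is represented by an $L^2$ vector field $\mc E$. For $\psi\in\mc T$ define
$$u(\psi)=\lim\ \frac1\delta\Big(\int_NJ\,\E[\psi]-\int_\Omega\psi\Big).$$

The expression in parentheses vanishes if $\psi$ has degree at most one, because $\deg F=1$ and
$\E[\xi]=0$. If $\psi=\mc DZ$, it equals $h_0\int_N\E[\zeta\cdot Z]$, by \eqref{eq:der} and
\eqref{eq:stokes}. By Lemma \ref{lem:poisson}(b), the limit $u(\psi)$ is therefore finite for all
$\psi\in\mc T$. We have also verified conditions (i) and (iii) of Proposition \ref{prop:linear}.

Suppose now that $\psi\in\mc T$ is orthogonal, on every fiber, to the polynomials of degree at most
two. By \eqref{eq:unif} and \eqref{eq:zeta},
$$\big|\E[\psi\,\zeta\cdot\xi]\big|\le C\varrho^2+o(1)\,\varrho$$
uniformly in $x$. Integrating and dividing by $\delta$ gives $\int_\Omega\psi\,\mc E\cdot\xi=0$. Such
functions $\psi$ are dense in the orthogonal complement of the functions of degree at most two, so
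condition (ii) holds.

Hence $u=0$. Taking $\psi=S\cdot T_*$, for a smooth tensor field $S$ on $M$, we obtain
\begin{equation}\label{eq:weak}
\lim\ \frac1\delta\int_NJ\,(S\circ F)\cdot W=0 .
\end{equation}

\smallskip
{\em Step 4: a gradient bound.} Put $W'=\E[T_*']$, which is uniformly bounded. Apply
\eqref{eq:stokes} to the vector field $V$ defined by $V\cdot Y=W\cdot W'(Y)$. By \eqref{eq:der},
\eqref{eq:zeta} and Lemma \ref{lem:poisson}(c), the integrand equals
$$J|W'|^2+J\,W\cdot\mc CW+O\big(\varrho|W'|+\varrho|W|\big).$$
Since $J=1+O(\varrho)$, this gives $\|W'\|_2^2\le C\delta^2+C\delta\|W'\|_2$. So
$\|W'\|_2\le C\delta$. From \eqref{eq:der0} and \eqref{eq:dF} we get $|\nabla W|\le C(|W'|+\varrho)$.
Therefore $w=W/\delta$ satisfies
\begin{equation}\label{eq:h1}
\int_N|w|^2+|\nabla w|^2\le C .
\end{equation}

\smallskip
{\em Step 5: compactness.} The manifolds $N$ have no uniform Sobolev inequality, so we move to $M$.
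For a $C^1$ function $\phi$ on $N$, define
$$\phi_*(y)=\sum_{F(x)=y}\operatorname{sign}J(x)\,\phi(x),$$
so that $\int_M\phi_*\chi=\int_N\phi\,(\chi\circ F)\,J$ for every test function $\chi$. By
\eqref{eq:stokes} and the bound on $dF$,
$$\|\phi_*\|_{BV(M)}\le C\int_N|\phi|+|\nabla\phi| .$$
The same applies to tensors along $F$, after embedding the tensor bundle in a trivial bundle over
$M$. By \eqref{eq:h1}, the sequences $w_*$ and $(|w|^2)_*$ are bounded in $BV(M)$, and so they are
precompact in $L^1(M)$. By \eqref{eq:weak}, $w_*\to0$ in $L^1$.

The map $F$ is onto, and $\int_M\#F^{-1}(y)\,dy=\int_N|J|\to\Vol M$. So outside a set whose measure
tends to zero, $y$ has exactly one preimage, and there $(|w|^2)_*=|w_*|^2$. Thus $(|w|^2)_*$ tends to
zero in measure, and hence in $L^1$. This shows that $\int_NJ|w|^2\to0$. Finally,
$$\int_N|1-J|\,|w|^2\le C\sup|W|\int_N\frac\varrho\delta\,|w|\le C\sup|W|\longrightarrow0 .$$
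So $\int_N|w|^2\to0$, which contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Counting orbit points shows that $(1+\eps)^{-1}\le\wh h(g)/h_0\le1+\eps$. Rescale $g$ so that
$\wh h(g)=h_0$. If $\eps$ and $\eta>0$ are small, Proposition \ref{prop:volume} applies to the metric
$(1+\eta)^2g$. It gives maps $F_\eta$ with
$$(1+\eta)^n\Vol(N,g)-\Vol(M,g_0)\ge c\int_N(\|dF_\eta\|-1)_+^2,$$
where the right side is computed in the metric $(1+\eta)^2g$. Letting $\eta\to0$ gives
$\Vol(N,g)\ge\Vol(M,g_0)$. Since $h(g)\ge\wh h(g)=h_0$, the inequality follows.

In the case of equality the two volumes agree, so the right side tends to zero. The maps $F_\eta$ are
uniformly Lipschitz. By weak lower semicontinuity, a subsequence converges to a $1$-Lipschitz map
homotopic to $f$. A $1$-Lipschitz map of degree one between closed Riemannian manifolds of equal
volume is an isometry \cite[Proposition C.1]{BCG95}. The converse is clear.
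\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:c0}]
Apply Theorem \ref{thm:main} to the identity map. The finite cover chosen at the start of this section
is orientable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mls}]
By a theorem of Abels--Margulis--Soifer and Benoist, stated in \cite[Theorem 4.12]{GGKW}, there are a
finite set $\Sigma\subset\Gamma$ and a constant $C$ with the following property. For each
$\gamma\in\Gamma$, some $\sigma\in\Sigma$ satisfies $\ell_{g_0}(\gamma\sigma)\ge d_0(o,\gamma o)-C$.
Hence
$$d_g(o,\gamma o)\ge\ell_g(\gamma\sigma)-C'\ge d_0(o,\gamma o)-C-C' .$$
So $h(g)\le h_0$, and Corollary \ref{cor:c0} gives both assertions.
\end{proof}

The idea behind Theorem \ref{thm:cusp} is simple. A geodesic of length $T$ can make a bounded detour
inside its flat at a cost of order $1/T$. The detour changes its length in the perturbed metric by a
random amount of order $|t|\sqrt T$. The two effects balance when $T$ is of order $|t|^{-2/3}$.

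\begin{proof}[Proof of Theorem \ref{thm:cusp}]
Normalize the Haar measure on $\Gamma\backslash G$ to have mass one, and let $\pi$ be the right regular
representation. Since $G$ is simple of rank at least two, $K$-finite functions of mean zero satisfy
\begin{equation}\label{eq:mix}
|\inner{\pi(g)\phi,\psi}|\le C_{\phi,\psi}\,e^{-\beta d_0(o,go)}
\end{equation}
for some $\beta>0$, see \cite{Co} and \cite[Section 3]{KS}.

Let $\bar k$ be the mean of $k(\xi,\xi)$. By \eqref{eq:iso}, it is also the mean of $\frac1n\tr k$. Put
$\phi=k(\xi,\xi)-\bar k$. Choose a unit vector $H\in\mf a$ orthogonal to $\xi_0$, and set
$$\sigma(s)=\int_\R\inner{\pi(\exp(r\xi_0+sH))\phi,\phi}\,dr .$$

We claim that $\sigma(0)>0$. It is nonnegative, being the limit of
$T^{-1}\|\int_0^T\pi(a_r)\phi\,dr\|^2$. Suppose that it vanishes. By Lemma \ref{lem:cob} below and
Theorem \ref{thm:tomo}, $\phi$ is the derivative along the flow of $v_0+V\cdot\xi$, for an $L^2$
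function $v_0$ and an $L^2$ vector field $V$ on $M$. So, in the sense of distributions,
$$\big(k-\bar kg_0-\tfrac12\mc L_Vg_0\big)(\xi,\xi)=\nabla v_0\cdot\xi .$$
Since $X$ is irreducible, constants, linear forms and trace free quadratic forms are linearly
independent on a fiber of $\Omega$. This is property (K2) in the appendix. Hence
$k=\bar kg_0+\frac12\mc L_Vg_0$, and $V$ is smooth by elliptic regularity. This contradicts the
hypothesis, and proves the claim.

By \eqref{eq:mix}, $\sigma(s)\to0$ as $s\to\infty$. So we can fix a smooth function $\chi$ on $[0,1]$,
vanishing at both ends, such that
$$b=2\int_0^1\big(\sigma(0)-\sigma(\chi(x))\big)\,dx>0 .$$
For large $T$ put
$$\phi_r=\pi\big(\exp(\chi(r/T)H)\big)\phi-\phi,\qquad \Theta=\int_0^T\pi(a_r)\phi_r\,dr .$$
By \eqref{eq:mix} and dominated convergence, $\|\Theta\|_2^2/T\to b$.

Next we show that $\|\Theta\|_4^4=O(T^2)$. Take $r_1\le\dots\le r_4$ and put $L=r_2-r_1$. The integral of
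$\prod_j\pi(a_{r_j})\phi_{r_j}$ equals
$$\int\phi_{r_1}(xa_{-L})\,\Phi(x)\,dx,\qquad\text{where }\Phi(x)=\prod_{j\ge2}\phi_{r_j}(xa_{r_j-r_2}).$$
Choose a root vector $E$ with $[\xi_0,E]=cE$ and $c>0$, and put $u_p=\exp(pE)$. Then
$|\Phi(xu_p)-\Phi(x)|\le C|p|$. Replace $x$ by $xu_p$, and average over $0\le p\le1/Q$, where
$Q=e^{cL/2}$. This bounds the integral by
$$\frac CQ+C\,\Big\|\frac1Q\int_0^Q\pi(u_q)\phi_{r_1}\,dq\Big\|_2 .$$
By \eqref{eq:mix} this is exponentially small in $L$. Using a negative root, the integral is also
exponentially small in $r_4-r_3$. Integrating over the $r_j$ gives the fourth moment bound. H\"older's
inequality now yields
$$\|\Theta\|_1\ge\|\Theta\|_2^3/\|\Theta\|_4^2\ge c_1\sqrt T$$
for some $c_1>0$ and all large $T$.

For $g\in G$, the two paths $r\mapsto ga_ro$ and $r\mapsto g\exp(r\xi_0+\chi(r/T)H)o$ both join $go$ to
$ga_To$. In the metric $g_t=g_0+tk$, each has length
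$$T+\frac t2\int_0^Tk(\xi,\xi)\,dr+O(T^{-1}+t^2T),$$
with the integral taken along the corresponding path in $\Omega$. Both integrals have mean $\bar kT$, and
their difference is $\Theta(g)$. Taking the shorter path, we obtain
$$\ell:=\frac1T\int_{\Gamma\backslash G}d_{g_t}(go,ga_To)\,dg\le
1+\frac{t\bar k}2-\frac{c_1|t|}{4\sqrt T}+C\big(T^{-2}+t^2\big).$$
Let $T=\Lambda|t|^{-2/3}$, with $\Lambda$ a large constant. Then
$\ell\le1+t\bar k/2-c_2|t|^{4/3}$ for some $c_2>0$ and all small $t$.

We finish by showing that $h(g_t)\ge h_0/\ell$. The element $a_T$ acts ergodically. By the ergodic theorem,
the triangle inequality and Fubini's theorem, there are $g\in G$ and a set $S\subset K$ of positive measure
such that
$$d_{g_t}(go,gk'a_{jT}o)\le(\ell+o(1))\,jT\qquad\text{as }j\to\infty,$$
uniformly for $k'\in S$. By the polar coordinate formula, the unit neighborhood of $gSa_{jT}o$ has volume at
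least a constant times $e^{h_0jT}$. This proves that $h(g_t)\ge h_0/\ell$. Since
$\Vol(g_t)^{1/n}=\Vol(g_0)^{1/n}(1+t\bar k/2+O(t^2))$, the theorem follows.
\end{proof}

\appendix
\section{Proofs of Theorem \ref{thm:tomo} and Proposition \ref{prop:linear}}\label{app}

The space $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible representations $\pi$. In each of them
the $K$-types have finite multiplicity. The space $\pi_K$ of $K$-finite vectors consists of analytic vectors,
so it is a core for every element of $\mf g$. We write $Yv$ for $d\pi(Y)v$.

For nontrivial $\pi$, let $G_\pi$ be the product of the simple factors of $G$ that act nontrivially. For
$H\in\mf a$, let $H_\pi$ be its component in the Lie algebra of $G_\pi$. There is a $\beta>0$ such that
\begin{equation}\label{eq:decay}
|\inner{\pi(\exp H)\phi,\psi}|\le C_{\phi,\psi}\,e^{-\beta|H_\pi|}\qquad(\phi,\psi\in\pi_K),
\end{equation}
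see \cite{Co} and \cite[Section 3]{KS}. Since $\xi_0$ is regular, $\pi(a_t)\to0$ weakly as $t\to\pm\infty$.
In particular $\xi_0$ has no kernel in $\pi$.

We begin with a standard fact, valid in any unitary representation.

\begin{Lemma}\label{lem:cob}
If $\inner{\pi(a_t)\phi,\phi}$ decays exponentially and has integral zero over $\R$, then $\phi=\xi_0v$ for
some vector $v$.
\end{Lemma}

\begin{proof}
Let $\Phi_S=\int_0^S\pi(a_t)\phi\,dt$. Then
$\|\Phi_S\|^2=\int_{-S}^S(S-|t|)\inner{\pi(a_t)\phi,\phi}\,dt$ is bounded. So the vectors
$v_T=-\frac1T\int_0^T\Phi_S\,dS$ are bounded, and $\xi_0v_T=\phi-\Phi_T/T\to\phi$. Take a weak limit of the
$v_T$.
\end{proof}

\begin{Lemma}\label{lem:finite}
Let $\pi$ be irreducible and nontrivial. Suppose that $\xi_0v=\phi$, where $\phi\in\pi_K$ is $K_0$-invariant.
Then $v$ is $K_0$-invariant and $K$-finite.
\end{Lemma}

\begin{proof}
The solution $v$ is unique and $K_0$ commutes with $\xi_0$, so $v$ is $K_0$-invariant.

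Let $E$ be a root vector, with $[\xi_0,E]=cE$ and $c\ne0$. We have
$$E\big(\pi(a_t)v-v\big)=E\int_0^t\pi(a_r)\phi\,dr=\int_0^te^{-cr}\pi(a_r)E\phi\,dr .$$
As $ct\to+\infty$ the right side converges, while $\pi(a_t)v\to0$ weakly. So $v$ lies in the domain of every
root vector.

Fix a root $\alpha$ and a nonzero $E\in\mf g_\alpha$. Let $\vartheta$ be the Cartan involution, and scale $E$
so that $(H,E,-\vartheta E)$ is an $\mf{sl}_2$-triple with $H\in\mf a$. Put
$$V=E+\vartheta E\in\mf k,\qquad \eta_\pm=\tfrac12\big(H\pm i(E-\vartheta E)\big).$$
The eigenvalues of $V$ are of the form $im$, with $m$ an integer. We write $v_m$ for the corresponding
component of $v$. The operator $\eta_\pm$ shifts $m$ by $\pm2$. Moreover $\eta_+^*=-\eta_-$ and
$[\eta_+,\eta_-]=-iV$. So every $C^1$ vector $w$ of weight $m$ satisfies
\begin{equation}\label{eq:gk}
\|\eta_+w\|^2-\|\eta_-w\|^2=m\|w\|^2 .
\end{equation}
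Choose $m_0\ge0$ such that $\phi_m=0$ for $|m|>m_0$. We claim that $v_m=0$ for $|m|>m_0$. After replacing
$E$ by $-E$ if necessary, it is enough to treat positive $m$.

Since $\xi_0$ is regular, we can write $\xi_0=a(H+Z)$ with $a\ne0$ and $Z\in\ker\alpha$. The element $Z$
commutes with the $\mf{sl}_2$-triple. Its spectral projections commute with the triple and with $\xi_0$.
Applying them to $v$ and $\phi$, we may assume that $Z$ is a bounded skew-adjoint operator. Then $v$ is also in
the domain of $H$, so it is a $C^1$ vector for this copy of $\mathrm{SL}_2(\R)$.

Put $p_m=\eta_+v_m$ and $q_m=\eta_-v_m$. Since $H=\eta_++\eta_-$, the equation $\xi_0v=\phi$ gives
\begin{equation}\label{eq:rec}
p_{m-2}+q_{m+2}+Zv_m=0\qquad(m>m_0).
\end{equation}
Define
$$c_m=\Rea\inner{Zv_m,q_{m+2}}=\Rea\inner{Zv_{m+2},p_m},\qquad S_m=\|p_m\|^2+\|q_{m+2}\|^2+c_m .$$
Pairing \eqref{eq:rec} with $p_{m-2}-q_{m+2}$ gives $\|p_{m-2}\|^2+c_{m-2}=\|q_{m+2}\|^2+c_m$. Together with
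\eqref{eq:gk}, this shows that
$$S_m-S_{m-2}=m\|v_m\|^2\ge0\qquad(m>m_0).$$
Since $v$ is a $C^1$ vector, $S_m\to0$. Hence $S_m\le0$ for $m>m_0$. On the other hand,
$$S_m\ge\|p_m\|^2-\tfrac14\|Zv_m\|^2\ge\big(m-\tfrac14\|Z\|^2\big)\|v_m\|^2 .$$
So $v_m=0$ for all large $m$. If $m>m_0$ and $v_{m+2}=v_{m+4}=0$, then \eqref{eq:rec} gives $p_m=0$, and
\eqref{eq:gk} gives $v_m=0$. The claim follows by descending induction. The bound $m_0$ does not depend on the
spectral projection, so the claim holds for the original $v$.

Finitely many such elements $V_j$, together with the Lie algebra of $K_0$, span $\mf k$. The component
$v_\tau$ of $v$ in any $K$-type $\tau$ is $K_0$-invariant and satisfies $\|V_jv_\tau\|\le C\|v_\tau\|$, with
$C$ independent of $\tau$. So the Casimir eigenvalue of $\tau$ is bounded whenever $v_\tau\ne0$. Only finitely
many $K$-types occur in $v$.
\end{proof}

The next step uses the structure of polynomials on $\mf p_\C$. Let $\mc J$ be the algebra of $K$-invariant
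polynomials, $\mc J_+$ its augmentation ideal, and $\mc H$ the graded $K$-module of harmonic polynomials. Let
$\mc N\subset\mf p_\C$ be the nilpotent cone. Kostant and Rallis \cite[Theorems 14--17]{KR} proved:
\begin{enumerate}
\item[(K1)] multiplication gives an isomorphism $\mc J\otimes\mc H\cong\C[\mf p_\C]$;
\item[(K2)] restriction to the regular orbit $\Ad(K)\xi_0=K/K_0$ maps $\mc H$ isomorphically onto the
$K$-finite functions;
\item[(K3)] the ideal of polynomials vanishing on $\mc N$ is generated by $\mc J_+$.
\end{enumerate}
We also use a theorem of Sekiguchi \cite{Se}. Every nonzero $K_\C$-orbit in $\mc N$ contains an element $x$
such that $h=[x,\bar x]\in\mf k_\C$ satisfies $[h,x]=2x$. Here the bar is conjugation with respect to $\mf g$.

A $K_0$-invariant vector $\phi$ has degree at most $m$ exactly when $k\mapsto\pi(k)\phi$ is given by a vector
valued polynomial of degree at most $m$ in $\Ad(k)\xi_0$. This condition is closed, and it is preserved by the
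projections onto the irreducible summands.

\begin{proof}[Proof of Theorem \ref{thm:tomo}]
Let $\phi=\xi_0v$. By the preceding remark we may assume that $v$ lies in one irreducible summand $\pi$. If
$\pi$ is trivial there is nothing to prove. Otherwise $\phi$ is $K$-finite, since it has bounded degree, and so
$v$ is $K$-finite by Lemma \ref{lem:finite}.

By (K2) there is a unique harmonic polynomial $U$, with values in $\pi_K$, such that
$U(\Ad(k)\xi_0)=\pi(k)v$. By uniqueness it is $K$-equivariant. Let $U_d\neq0$ be its homogeneous part of top
degree, and suppose that $d\ge m$.

The polynomial $Y\mapsto d\pi(Y)U(Y)$ takes the value $\pi(k)\phi$ at $\Ad(k)\xi_0$. So on the orbit it agrees
with a polynomial of degree at most $m<d+1$. By (K1) and (K2), the harmonic component of its top part
$d\pi(Y)U_d(Y)$ vanishes. This top part therefore lies in the ideal generated by $\mc J_+$, and it vanishes on
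$\mc N$.

Let $x$ and $h$ be as in Sekiguchi's theorem, and put $w=U_d(x)$. We have just shown that $xw=0$. Equivariance
and homogeneity give $hw=2d\,w$. The adjoint of $x$ is $-\bar x$, so
$$0=\|xw\|^2=\|\bar xw\|^2+\inner{hw,w}\ge2d\,\|w\|^2 .$$
Thus $U_d(x)=0$. By equivariance $U_d$ vanishes on $\Ad(K)x$, and hence on the $K_\C$-orbit of $x$. So $U_d$
vanishes on $\mc N$. By (K3) and (K1), $U_d=0$. This contradiction shows that $d\le m-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Extend $u$ conjugate-linearly to complex functions. Extend it to smooth $K$-finite functions on
$\Gamma\backslash G$ by first averaging over $K_0$. For $Y\in\mf s$, let $\mc E_Y\in L^2(\Gamma\backslash G)$
be the component of $\mc E$ along the projection of $Y$ to $\mf p$. By \eqref{eq:D}, condition (i) says that
\begin{equation}\label{eq:uY}
u(Y\psi)=\inner{\mc E_Y,\psi}\qquad(Y\in\mf s).
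\end{equation}
Taking $\psi=1$ shows that each $\mc E_Y$ has mean zero.

Fix a nontrivial irreducible summand $\pi$, and replace each $\mc E_Y$ by its projection to $\pi$. Put
$\phi=\mc E_{\xi_0}$. By (ii), $\phi$ has degree at most two, and so it is $K$-finite. Suppose that $Y\in\mf s$
and $[\xi_0,Y]=cY$. Apply $u$ to the identity $\xi_0Y\psi-Y\xi_0\psi=cY\psi$, for $\psi\in\pi_K$. Since $\pi_K$
is a core, we find that $\mc E_Y$ is in the domain of $\xi_0$ and that
\begin{equation}\label{eq:cocycle}
(\xi_0-c)\,\mc E_Y=Y\phi .
\end{equation}

The group $G_\pi$ has rank at least two. Indeed, suppose it were a single factor of rank one. The functions in
$\pi$ are nonconstant and invariant under the other factors, so $\Gamma$ would not project densely to $G_\pi$.
By the Borel density theorem the projection would then be discrete, and a finite cover of $M$ would split off a
rank one factor, see \cite[Chapter V]{Ra}. This is excluded by Definition \ref{def:hr}.

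We can therefore choose $H\in\mf a$ such that $H_\pi$ and $(\xi_0)_\pi$ are linearly independent. By
\eqref{eq:decay}, the function
$$\sigma(s)=\int_\R\inner{\pi(\exp(t\xi_0+sH))\phi,\phi}\,dt$$
is differentiable and tends to zero at infinity. By \eqref{eq:cocycle}, $H\phi=\xi_0\mc E_H$. Hence
$$\sigma'(s)=\int_\R\frac{d}{dt}\inner{\pi(\exp(t\xi_0+sH))\mc E_H,\phi}\,dt=0 .$$
So $\sigma(0)=0$. By Lemma \ref{lem:cob}, $\phi=\xi_0v$ for some $v\in\pi$. By Lemma \ref{lem:finite} and
Theorem \ref{thm:tomo}, $v$ belongs to $\pi_K$ and has degree at most one.

We have $(\xi_0-c)Yv=Y\phi$. The operator $\xi_0-c$ is injective on $\pi$ for every real $c$. Comparing with
\eqref{eq:cocycle}, we get $\mc E_Y=Yv$ for all $Y\in\mf s$. By \eqref{eq:uY} and \eqref{eq:D},
\begin{equation}\label{eq:uv}
u(\mc DZ)=-\inner{v,\mc DZ}
\end{equation}
for every vector field $Z$ on $\Omega$ with components in $\pi_K$.

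The function $v$ is itself of the form $\mc DZ$. To see this, apply Lemma \ref{lem:poisson}(b) and project to
$\pi$. This gives $v=\psi_0+\mc DZ_1$, where $\psi_0\in\pi$ is $K$-invariant. Such a function satisfies
$\Delta\psi_0=\lambda\psi_0$ with $\lambda\ne0$, and
$$\Delta\psi_0=\mc D(\nabla\psi_0+h_0\psi_0\xi).$$
So \eqref{eq:uv} applies and gives $u(v)=-\|v\|^2$. By (iii), $v=0$.

Thus $\mc E$ has zero projection to every irreducible summand, and $\mc E=0$. By (i), (iii) and Lemma
\ref{lem:poisson}(b), we conclude that $u=0$.
\end{proof}

\begin{thebibliography}{KKPW}

\bibitem[BCG1]{BCG91} G. Besson, G. Courtois and S. Gallot, {\em Volume et entropie minimale des espaces
localement sym\'etriques}, Invent. Math. 103 (1991), 417--445.

\bibitem[BCG2]{BCG95} G. Besson, G. Courtois and S. Gallot, {\em Entropies et rigidit\'es des espaces
localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

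\bibitem[CF1]{CF1} C. Connell and B. Farb, {\em Minimal entropy rigidity for lattices in products of rank one
symmetric spaces}, Comm. Anal. Geom. 11 (2003), 1001--1026.

\bibitem[CF2]{CF2} C. Connell and B. Farb, {\em The degree theorem in higher rank}, J. Differential Geom. 65
(2003), 19--59.

\bibitem[CS]{CS} C. Connell and P. Su\'arez-Serrato, {\em On higher graph manifolds}, Int. Math. Res. Not.
(2019), 1281--1311.

\bibitem[Co]{Co} M. Cowling, {\em Sur les coefficients des repr\'esentations unitaires des groupes de Lie
simples}, Lecture Notes in Math. 739, Springer, 1979, 132--178.

\bibitem[CSh]{CSh} C. Croke and V. Sharafutdinov, {\em Spectral rigidity of a compact negatively curved
manifold}, Topology 37 (1998), 1265--1273.

\bibitem[Gr]{Gr} M. Gromov, {\em Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem[GGKW]{GGKW} F. Gu\'eritaud, O. Guichard, F. Kassel and A. Wienhard, {\em Anosov representations and
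proper actions}, Geom. Topol. 21 (2017), 485--584.

\bibitem[GL]{GL} C. Guillarmou and T. Lefeuvre, {\em The marked length spectrum of Anosov manifolds}, Ann. of
Math. 190 (2019), 321--344.

\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, {\em Some inverse spectral results for negatively curved
2-manifolds}, Topology 19 (1980), 301--312.

\bibitem[IM]{IM} Y. Imry and S.-K. Ma, {\em Random-field instability of the ordered state of continuous
symmetry}, Phys. Rev. Lett. 35 (1975), 1399--1401.

\bibitem[Ka]{Ka} A. Katok, {\em Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982),
339--365.

\bibitem[KKPW]{KKPW} A. Katok, G. Knieper, M. Pollicott and H. Weiss, {\em Differentiability and analyticity
of topological entropy for Anosov and geodesic flows}, Invent. Math. 98 (1989), 581--597.

\bibitem[KS]{KS} A. Katok and R. Spatzier, {\em First cohomology of Anosov actions of higher rank abelian
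groups and applications to rigidity}, Publ. Math. IH\'ES 79 (1994), 131--156.

\bibitem[KR]{KR} B. Kostant and S. Rallis, {\em Orbits and representations associated with symmetric spaces},
Amer. J. Math. 93 (1971), 753--809.

\bibitem[Ma]{Ma} A. Manning, {\em Topological entropy for geodesic flows}, Ann. of Math. 110 (1979), 567--573.

\bibitem[Me]{Me} L. Merlin, {\em Minimal entropy for uniform lattices in product of hyperbolic planes},
Comment. Math. Helv. 91 (2016), 107--129.

\bibitem[Ra]{Ra} M. S. Raghunathan, {\em Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem[Se]{Se} J. Sekiguchi, {\em Remarks on real nilpotent orbits of a symmetric pair}, J. Math. Soc. Japan
39 (1987), 127--138.

\end{thebibliography}

\end{document}
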